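\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Qb}{\breve{\QQ}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
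\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\mupi}{\mu_{p^\infty}}
\newcommand{\scn}{\mathrm{sc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fl}{Fl}

\title{The algebraic orbits of theta flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Theta operators are derivatives of formal flows on moduli spaces of abelian varieties. We describe all algebraic orbits of these flows in characteristic $p$, namely the Tate-linear subvarieties of the central leaves of $\cA_g$, for every prime and every Newton polygon. Up to isogeny, they are exactly the varieties attached to a semisimple $\QQ$-group of quasi-isogenies and a Newton point with slopes in $[0,1]$. No Shimura datum is needed, and the groups $G_2$, $F_4$ and $E_8$ occur. This answers a question of Chai--Oort and D'Addezio--van Hoften in the negative, and it yields new abelian varieties with prescribed Galois representations over function fields.
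\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Theta operators and their flows}
Katz's operator $\vartheta=q\,d/dq$ on modular forms \cite{katz} was reinterpreted by Howe \cite{howe} as the derivative of an action of $\mupi$ on the ordinary Igusa tower. Fiore \cite{fiore} carried this idea beyond the ordinary locus, to the part of the Siegel threefold where the $p$-rank is at least one. His action deforms the universal $p$-divisible group by a Kummer extension, and then deforms the abelian surface by Serre--Tate theory. Related actions on $\mu$-ordinary Igusa varieties are studied in \cite{ghh}.

Flows of this kind exist for every Newton polygon. Let $k=\overline{\FF}_p$ and let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. Let $\cC\subset\cA_g$ be a central leaf, that is, the locus where the polarized $p$-divisible group has a given geometric isomorphism type. For $x\in\cC(k)$, the infinitesimal self-quasi-isogenies of $A_x[p^\infty]$ that preserve the polarization form a unipotent formal group. It acts transitively on the formal completion $\cC^{/x}$ (see \cite{co2,dvh}). We refer to this action as the \emph{theta flow}. At an ordinary point it is translation in the Serre--Tate torus.

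\subsection{Tate-linear subvarieties}
The theta flow is governed by a nilpotent Lie algebra $\fu_x$ with a Frobenius. Each Frobenius-stable subalgebra $\fb\subset \fu_x$ has an orbit $V(\fb)\subset \cC^{/x}$. An irreducible closed subvariety $Z\subset\cC$ is \emph{Tate-linear} if $Z^{/x}$ is such an orbit at some smooth point $x$. Thus Tate-linear subvarieties are the algebraic orbits of theta flows, and one would like to know all of them.

In characteristic zero, linearity in Serre--Tate coordinates characterizes Shimura subvarieties \cite{moonen}. Chai \cite{chai2} conjectured the analogue for the ordinary locus modulo $p$, and Jiang \cite{jiang} proved a number of cases. For arbitrary leaves, Chai and Oort raised the corresponding question \cite[Question 7.7]{co2}. In the form given to it by D'Addezio and van Hoften \cite[8.7.2]{dvh}, it asks whether every Tate-linear subvariety is a component of a central leaf in the special fibre of a Shimura variety of Hodge type. Recently Grammatica \cite{gram}, building on \cite{dvh}, proved that Tate-linearity at one smooth point implies it at all smooth points.

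B\"ultel found earlier that moduli of abelian varieties can behave exotically modulo $p$. He constructed abelian schemes whose monodromy has a factor of type $G_2$ \cite{bultel1}. For odd $p$, he also interpreted the special fibres of some Shimura varieties of type $E_7$ in terms of abelian varieties \cite{bultel2}. The latter construction goes through auxiliary Shimura varieties of Hodge type, and requires a totally real field in which $p$ is inert and many compact real factors.

\subsection{Our main results}
For a polarized abelian variety $A_0$ over $k$, let $\UU(A_0)$ be the algebraic $\QQ$-group of self-quasi-isogenies preserving the polarization. Its group of real points is compact. Let $(D,F_0)$ be the rational Dieudonn\'e module of $A_0$, a vector space over $\Qb=W(k)[1/p]$.

\begin{definition}\label{def datum}
A \emph{datum} $(A_0,I,b)$ consists of a principally polarized abelian variety $A_0$ over $k$, a connected semisimple $\QQ$-subgroup $I\subset\UU(A_0)$, and a $\sigma$-conjugacy class $b$ in $I^{\scn}(\Qb)$, such that
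\begin{enumerate}[(i)]
\item the slopes of the isocrystal $(D,bF_0)$ lie in $[0,1]$;
\item the Newton cocharacter $\nu_b$ is nontrivial in every $\QQ$-simple factor of $I^{\scn}$.
\end{enumerate}
\end{definition}

Two irreducible subvarieties of central leaves are \emph{isogenous} if they have geometric generic points, with values in the same field, whose abelian varieties are isogenous. By a monodromy group we mean the identity component of a geometric monodromy group. As usual, $2\rho$ is the sum of the positive roots, and $\nu_b$ is taken dominant. Our main result combines Theorems \ref{thm existence} and \ref{thm converse}.

\begin{theoremIntro}\label{A}
Let $p$ be any prime.
\begin{enumerate}[(1)]
\item Every datum $(A_0,I,b)$ with $\dim A_0=g$ gives a Tate-linear subvariety $Z(A_0,I,b)$ of a central leaf of $\cA_g$, well defined up to isogeny. It has dimension $\langle2\rho,\nu_b\rangle$, and its Newton polygon is that of $(D,bF_0)$. Its $\ell$-adic monodromy group is $I_{\QQ_\ell}$ for every $\ell\ne p$, and its overconvergent $p$-adic monodromy group is $I_{\Qb}$.
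\item Every Tate-linear subvariety of a central leaf of $\cA_g$ is isogenous to some $Z(A_0,I,b)$.
\end{enumerate}
\end{theoremIntro}

A datum involves no minuscule cocharacter and no Hermitian symmetric domain. Hence the question above has a negative answer (Theorem \ref{thm exceptional}).

\begin{theoremIntro}\label{B}
For every prime $p$, there are Tate-linear subvarieties of $\cA_7$, $\cA_{26}$ and $\cA_{248}$, of dimensions $3$, $8$ and $23$, with monodromy groups $G_2$, $F_4$ and $E_8$ respectively. None of them is isogenous to a component of a central leaf of a Shimura variety of Hodge type.
\end{theoremIntro}

Theorem \ref{A} also produces abelian varieties with prescribed Galois representations (Theorem \ref{thm galois}).

\begin{theoremIntro}\label{C}
Let $A$ be a polarized abelian variety of dimension $g$ over a field $L$ finitely generated over $\FF_p$. Let $\rho_\ell$ and $\nu_A$ be its Galois representations and its Newton cocharacter, with values in $\GSp_{2g}$. Let $r$ be a representation of $\GSp_{2g}$ over $\QQ$ in which each scalar $t$ acts by $t$. If the weights of $r\circ\nu_A$ lie in $[0,1]$, then over a finite extension of $L$ there is an abelian variety $J$ with $V_\ell(J)\cong r\circ\rho_\ell$ for all $\ell\neq p$.
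\end{theoremIntro}

For example, if the slopes of $H^{2i+1}(A)$ lie in $[i,i+1]$, then $H^{2i+1}(A)(i)\cong H^1(J)$ for an abelian variety $J$. Such an ``intermediate Jacobian'' is predicted by the generalized Tate conjecture. When $L$ is finite it is provided by Honda--Tate theory.

The main new step is an algebraization argument. We deform $A_0$ in $n=\langle 2\rho,\nu_b\rangle$ formal variables inside a Rapoport--Zink space, and we must show that the Zariski closure of this family still has dimension $n$. After a restriction of scalars, the family extends along a configuration of projective lines which is finite modulo a $p$-arithmetic subgroup of $I(\QQ)$. The intersection numbers of this configuration force a nonzero section of degree $d$ to vanish to order $O(d)$ at some vertex. So only $O(d^n)$ sections are independent on the family.

Counting sections in this way is the classical method of Siegel; see \cite{bost} for its use on formal schemes. Bounding monodromy by applying the count to finite covers is in the spirit of \cite{nori}. Part (2) adapts Chai's study of Hecke orbits through local stabilizers and the boundary \cite{chai1}. Both parts use the monodromy theorems of \cite{da2,dvh,gram}, in the form of Proposition \ref{prop criterion}. We do not determine when two data give isogenous varieties.

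\subsection{Outline}
Section \ref{sec prelim} collects facts on monodromy and Dieudonn\'e theory. Section \ref{sec local} sets up the formal families, and Section \ref{sec construct} algebraizes them. Section \ref{sec hecke} uses Hecke operators to attach a datum to any Tate-linear subvariety. Section \ref{sec galois} proves Theorems \ref{B} and \ref{C}.

\section{Preliminaries and conventions}\label{sec prelim}

\subsection{Notation}
For a $k$-algebra $R$ we put $\KK(R)=W(R)[1/p]$, with Frobenius $\sigma$. Moduli spaces of polarized abelian varieties are taken over $k$, with a full level structure of level $N\geq3$ prime to $p$. For an abelian variety $A$ over $k$, $V_\ell(A)$ is the rational Tate module if $\ell\ne p$, and $V_p(A)$ is the rational covariant Dieudonn\'e module, with slopes in $[0,1]$. The letter $v$ denotes any prime.

Let $C=k((t^{\RR}))$ be the field of Hahn series, $\OO_C$ its valuation ring and $\varpi$ a nonzero element of the maximal ideal. The field $C$ is complete and algebraically closed, with residue field $k$. Every ring $k[[t_1,\dots,t_d]]$ embeds continuously into $\OO_C$. For a polarized abelian variety $A$ over $C$, we write $\overline Z(A)$ for the Zariski closure of its moduli point.

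\begin{lemma}\label{lem moduli}
Isogenous polarized abelian varieties $A,A'$ over $C$ whose $p$-divisible groups descend to $k$ are defined over the same algebraically closed subfields of $C$. In particular, $\dim\overline Z(A)=\dim\overline Z(A')$.
\end{lemma}
\begin{proof}
Homomorphisms of $p$-divisible groups do not change under extension of algebraically closed fields. So the kernel of an isogeny is defined over any algebraically closed field of definition of its source.
\end{proof}

\subsection{Monodromy groups}
Let $A$ be an abelian scheme over a smooth connected $k$-variety $Y$, and let $y\in Y(k)$. We denote by $\Mon_v(A,y)\subset\GL(V_v(A_y))$ the identity component of the monodromy group of the Tate module if $v\neq p$, and of the overconvergent isocrystal if $v=p$. Let $\pi$ be a sufficiently divisible power of a Frobenius endomorphism of $A_y$. It is central in $\End^0(A_y)$ and normalizes $\Mon_v(A,y)$. Let $\cE\subset\End^0(A_y)$ be the endomorphism algebra of the geometric generic fibre. We use two known facts.
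\begin{enumerate}[(M1)]
\item The group $\Mon_v(A,y)$ is semisimple, and its dimension does not depend on $v$ \cite{da1}. Hence it is unchanged under dominant pullback, as this is clear for $v\ne p$.
\item The commutant of $\Mon_v(A,y)$ and $\pi$ in $\End(V_v(A_y))$ is the scalar extension of $\cE$. This is Tate's conjecture for homomorphisms over function fields, due to Zarhin and Mori for $v\ne p$ (see \cite{mb}) and to de Jong \cite{dj} for $v=p$.
\end{enumerate}

Now let $A$ be a polarized abelian scheme over $\OO_C$. Choose a smooth alteration $Y\to\overline Z(A)$ and lift the $\OO_C$-point to $Y$. Let $y$ be its centre, and put $\Mon_v(A)=\Mon_v(A,y)\subset\GL(V_v(A_k))$. Any two choices are dominated by a third. So this group is well defined, and it is compatible with isogenies.

\begin{lemma}\label{lem finite}
Only finitely many groups $\Mon_v(A)$ occur as $A$ ranges over the $\OO_C$-points with a given closure $\overline Z$ and a given centre.
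\end{lemma}
\begin{proof}
Use the same alteration $Y$ for all these points. The spaces $\Lie\Mon_v(A,y)$ are the fibres of a sub-local system, or a sub-isocrystal, of $\End V_v$. The abelian scheme is constant along any smooth connected curve mapping into a fibre of $Y\to\overline Z$, and so is this subobject. Hence $\Mon_v(A,y)$ only depends on the connected component of the fibre containing $y$.
\end{proof}

A prime-to-$p$ quasi-isogeny $\gamma\in\UU(A_k)(\QQ)$ acts on the deformation space of $A_k$ through $A_k[p^\infty]$. It moves $A$ to a deformation $\gamma A$, and it lifts to a quasi-isogeny $A\to\gamma A$.

\begin{lemma}\label{lem rational}
Let $I\subset\UU(A_k)$ be connected semisimple, with $\Mon_\ell(A)\subset I_{\QQ_\ell}$ for a prime $\ell\neq p$. Suppose that $\overline Z(\gamma A)=\overline Z(A)$ for all $\gamma$ in a Zariski dense subgroup $\Delta\subset I(\QQ)$ of prime-to-$p$ quasi-isogenies. Then there is a connected normal $\QQ$-subgroup $I_1\subset I$ with $\Mon_\ell(A)=I_{1,\QQ_\ell}$ and $\Mon_p(A)=I_{1,\Qb}$.
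\end{lemma}
\begin{proof}
We have $\Mon_v(\gamma A)=\gamma\Mon_v(A)\gamma^{-1}$. By Lemma \ref{lem finite}, a subgroup of finite index of $\Delta$ normalizes $\Mon_v(A)$, and hence so does $I$. In particular $\Mon_\ell(A)$ is normal in $I_{\QQ_\ell}$. As $I$ commutes with $\pi$, (M2) shows that the complementary factor is $(I\cap\cE^\times)^\circ_{\QQ_\ell}$. So $\Mon_\ell(A)=I_{1,\QQ_\ell}$ for a normal $\QQ$-subgroup $I_1$, and $I_1$ commutes with $\cE$.

Each $x\in\Lie I_{1,\Qb}$ normalizes the semisimple algebra $\mathfrak m=\Lie\Mon_p(A)$. So it is uniquely $x'+x''$, with $x'\in\mathfrak m$ and $x''$ centralizing $\mathfrak m$. By uniqueness $x''$ commutes with $\pi$, so $x''\in\cE\otimes\Qb$. It is central in this algebra, because $x$ and $x'$ commute with $\cE$. The Lie algebra homomorphism $x\mapsto x''$ is therefore zero. Thus $I_{1,\Qb}\subset\Mon_p(A)$, and (M1) gives equality.
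\end{proof}

\subsection{A criterion for Tate-linearity}
Let $x$ be a $k$-point of a central leaf $\cC\subset\cA_g$. The Lie algebra $\fu_x$ is the part of negative slope of $\mathfrak{sp}(V_p(A_x))$. For a Frobenius-stable subalgebra $\fb\subset \fu_x$, the orbit $V(\fb)\subset\cC^{/x}$ is a smooth formal subscheme. Its dimension is the sum of the absolute values of the slopes of $\fb$, and its formation is equivariant for automorphisms of the polarized $p$-divisible group \cite{co2,dvh,gram}.

Let $Z\subset\cC$ be irreducible and closed, and let $x$ be a smooth point of $Z$. Put $\fb_x=\fu_x\cap\Lie\Mon_p(A,x)$. Let $\delta(Z)$ be the sum of the positive slopes of $\Lie\Mon_p(A,x)$. It does not depend on $x$, since the Newton polygon of $A$ is constant.

\begin{proposition}\label{prop criterion}
We have $\dim Z\le\delta(Z)$, with equality if and only if $Z$ is Tate-linear. In that case $Z^{/x}=V(\fb_x)$ at every smooth point $x$.
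\end{proposition}
\begin{proof}
By \cite{da2} and \cite[Theorem II]{dvh}, the monodromy group of the isocrystal restricted to $Z^{/x}$ is unipotent with Lie algebra $\fb_x$. By \cite[Theorem 1.1]{gram}, this implies $Z^{/x}\subset V(\fb_x)$. The latter has dimension $\delta(Z)$. Conversely, if $Z^{/x}=V(\fb)$, then $\fb_x\subset\fb$ by \cite[Theorem 6.1.1]{dvh}.
\end{proof}

\subsection{Deformations with $I$-structure}\label{subsec deform}
Fix a polarized abelian variety $A_0$ over $k$ and a connected semisimple subgroup $I\subset\UU(A_0)$. Write $D=D^0\oplus D^{\mathrm{mid}}\oplus D^1$, according to whether the slope is $0$, in $(0,1)$, or $1$.

Let $\fM$ be the Rapoport--Zink space over $k$ of $p$-divisible groups with a quasi-isogeny to $A_0[p^\infty]$, on which a fixed, sufficiently large $p$-power multiple of the polarization is integral \cite{rz}. For each prime-to-$p$ level $K^p$ there is a uniformization map $\Theta$ from $\fM$ to a moduli space of polarized abelian varieties. It is invariant under $\UU(A_0)(\QQ)\cap K^p$ and induces isomorphisms of completed local rings.

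A \emph{test ring} is a perfect $k$-algebra $\OO$ that is complete and separated for a finitely generated ideal $\fa$. The ring $\KK(\OO/\fa)$ does not depend on the ideal of definition $\fa$. For objects over $\KK(\OO)$, we write $x\equiv y$ if they become equal over $\KK(\OO/\fa)$.

\begin{lemma}\label{lem dieudonne}
Let $\OO$ be a test ring and let $\beta\in I(\KK(\OO))$ satisfy $\beta\equiv1$. Let $M=M^0\oplus M^{\mathrm{mid}}\oplus M^1\subset D\otimes\KK(\OO)$ be a free $W(\OO)$-lattice with $pM\subset\beta F_0M\subset M$.
\begin{enumerate}[(a)]
\item There is a functorial point $z(\beta,M)\in\fM(\Spf\OO)$ with Dieudonn\'e module $(M,\beta F_0)$, whose quasi-isogeny respects the three summands and induces the identity of $D\otimes\KK(\OO/\fa)$. It is unchanged by $(\beta,M)\mapsto(h\beta\sigma(h)^{-1},hM)$ for $h\in I(\KK(\OO))$ with $h\equiv1$.
\item Let $\OO$ be the completed perfection of $R[[t]]$, where $R$ is perfect and $t$ is a finite set of variables. If $\beta$ and a basis of $M$ have coordinates in $\KK(R[[t]])$, then $z(\beta,M)$ is defined over $R[[t^{1/p^c}]]$ for some $c$.
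\end{enumerate}
\end{lemma}
\begin{proof}
We use three results. Over perfect rings, $p$-divisible groups are equivalent to Dieudonn\'e modules. Over any $k$-algebra, formal $p$-divisible groups are equivalent to nilpotent displays. Both equivalences are compatible with base change and duality \cite{lau,zink}. Finally, displays up to isogeny embed fully faithfully into isodisplays \cite[Proposition 66]{zink}.

(a) Since $I$ is semisimple, $\beta$ has determinant $1$ on each summand. Hence $M^0$ and $M^1$ define a multiplicative and an \'etale group. Such groups are rigid, so their quasi-isogenies can be defined over the perfect ring $\OO/\sqrt{\fa}$. The display of $M^{\mathrm{mid}}$ over $\OO/\fa$ is nilpotent, and so is its dual. Its isodisplay is the base change of $D^{\mathrm{mid}}$, which gives the remaining quasi-isogeny. The polarization lifts because $\beta$ is symplectic. The last assertion holds because $h$ induces an isomorphism compatible with the quasi-isogenies.

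(b) If $x\in W(\OO)$ and $p^cx\in W(R[[t]])$, then $x\in W(S)$ for $S=R[[t^{1/p^c}]]$. So for large $c$ the matrices of Frobenius and Verschiebung on $M$ have entries in $W(S)$. The Hodge filtration is then a direct summand over $S$, because $S$ is a direct summand of the $S$-module $\OO$. Thus the display of $M^{\mathrm{mid}}$ descends to $S$. The other two summands, and the quasi-isogeny, come from $R$ by rigidity.
\end{proof}

\begin{definition}
An \emph{$I$-deformation} of $A_0$ is a polarized abelian scheme over $\OO_C$ of the form $\Theta z(\beta,M)$, together with the resulting quasi-isogeny from its special fibre to $A_0$. Its \emph{type} is the $\sigma$-conjugacy class of $\beta$ over $C$.
\end{definition}

Changing $M$ changes an $I$-deformation by an isogeny. The next three lemmas show that $\beta$ is essentially unique, and that it exists whenever the monodromy allows it.

\begin{lemma}\label{lem unique}
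Let $\beta,\beta'$ define $I$-deformations, and let $h\in\GL(D\otimes\KK(\OO_C))$ satisfy $h\equiv1$ and $h\beta F_0=\beta'F_0h$. Then $h\in I(\KK(\OO_C))$.
\end{lemma}
\begin{proof}
Give $\KK(\OO_C)$ the multiplicative norm $|\sum[x_i]p^i|=\max|x_i|p^{-i}$. If $x\equiv0$, then up to a constant $|\sigma^m(x)|$ is at most $\sup_i|\varpi|^{p^{m-i}}p^{-i}$, which is $O(p^{-m})$. So the products $\beta_m=\beta\sigma(\beta)\cdots\sigma^{m-1}(\beta)$ converge to a point of $I$ over the completed fraction field. The same holds for $\beta'_m$.

Put $\Phi(h)=F_0hF_0^{-1}$. Then $h=\beta'_m\Phi^m(h)\beta_m^{-1}$. The slopes on $D^0$ and $D^1$ remain $0$ and $1$ for $\beta F_0$ and $\beta'F_0$, so $h$ has no component between these two summands. On the other components of $\End(D)$ the slopes of $\Phi$ are greater than $-1$. Hence $\Phi^m(h)\to1$, and $h$ is a point of $I$.
\end{proof}

\begin{lemma}\label{lem lifting}
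Let $\cB$ be a smooth affine group scheme over $W(k)$ with generic fibre $I_{\Qb}$. Every element of $I(\KK(\OO_C/\varpi))$ with image $1$ in $I(\Qb)$ lifts to $\cB(W(\OO_C))$.
\end{lemma}
\begin{proof}
An element of the kernel of $\KK(\OO_C/\varpi)\to\Qb$ is represented by a sum $\sum_{i\gg-\infty}[x_i]p^i$ with all $|x_i|<1$. Each single term is $\equiv0$, so the terms with $i<0$ may be dropped. Hence the kernel lies in the image of $W(\OO_C)$, and the given element is a point of $\cB$ with values in that image. It lifts because $W(\OO_C)$ is a henselian local ring.
\end{proof}

\begin{lemma}\label{lem structure}
Let $A$ be a polarized abelian scheme over $\OO_C$, with a quasi-isogeny $A_k\to A_0$ that makes it a point of $\fM$. If $\Mon_p(A)\subset I_{\Qb}$, then $A$ is an $I$-deformation. If equality holds, the generic slopes of the isocrystal $\Lie\Mon_p$ are the slopes of $\mathrm{Ad}(\beta)\sigma$ on $\Lie I$.
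\end{lemma}
\begin{proof}
Take $(Y,y)$ as in the definition of $\Mon_p(A)$. After a finite \'etale cover, the monodromy group of the isocrystal is connected. The tensors on $D$ fixed by $I$ then extend uniquely to horizontal tensors on $Y$, and Frobenius acts on them through $F_0$.

Write $\widehat\OO_{Y,y}=k[[t]]$ and evaluate the isocrystal on $W(k)[[t]]$. The tensor-preserving isomorphisms from $D$ form an $I$-torsor with a Frobenius structure and a canonical section at $t=0$. Pull it back to $\KK(\OO_C)$ along $t\mapsto[t]$. It becomes trivial, since all torsors under connected reductive groups over $\KK(\OO_C)$ are trivial \cite{anschutz}. By Lemma \ref{lem lifting}, we can choose a section that is $\equiv$ to the canonical one. In this frame Frobenius is $\beta F_0$ with $\beta\equiv1$.

The three projectors of $D$ are among the tensors. By full faithfulness of Dieudonn\'e theory over $Y$, they split $A[p^\infty]$ up to isogeny, compatibly with the quasi-isogeny to $A_0[p^\infty]$. On each summand a quasi-isogeny over $\OO_C/\varpi$ is determined by its effect over $\KK(\OO_C/\varpi)$. So $A$ comes from the point of Lemma \ref{lem dieudonne}. If equality holds, $\Lie\Mon_p$ is the adjoint bundle of the torsor, which gives the last assertion.
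\end{proof}

\section{The local setting}\label{sec local}

In this section and the next, $(A_0,I,b)$ satisfies condition (i) of Definition \ref{def datum}, and $n=\langle2\rho,\nu_b\rangle>0$. Condition (ii) is not assumed. The polarization need not be principal until Section \ref{subsec existence}. Put $G=I_{\QQ_p}$.

Fix a $\sigma$-stable alcove in a $\sigma$-stable apartment of the building of $G_{\Qb}$. Let $\cB$ be its Iwahori group scheme and $W_{\mathrm{aff}}$ the affine Weyl group. For a perfect $k$-algebra $R$ we abbreviate $\cB(W(R))$ to $\cB(R)$, and likewise for other parahoric group schemes. Let $\Fl$ be the neutral component of the Witt vector affine flag variety, which is ind-projective in the perfect sense \cite{zhu,bs}. Let $G_1(R)\subset G(\KK(R))$ be the preimage of $\Fl(R)$. Elements $w\in W_{\mathrm{aff}}$ are lifted to elements $\dot w$ coming from $G^{\scn}$.

\subsection{A line in the building}
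An element $w\in W_{\mathrm{aff}}$ is \emph{straight} if $w\sigma(w)\cdots\sigma^{m-1}(w)$ has length $m\,\ell(w)$ for all $m$. The class $b$ contains a straight element. Any such element $w$ has length $n$, and every element of $\cB(C)\dot w\cB(C)$ is $\sigma$-conjugate to $\dot w$ under $\cB(C)$. See \cite[\S\S3--4]{he1}, and \cite{he2} for general groups.

\begin{lemma}\label{lem line}
One can choose a straight element $w$ in the class $b$ and a point $x$ of the open base alcove such that $w\sigma(x)=x+\mathbf v$, where $\mathbf v$ is fixed by the linear part of $w\sigma$.
\end{lemma}
\begin{proof}
Start with any straight element $w_0$ in the class. Some power $(w_0\sigma)^e$ is a translation, say by $e\mathbf v$. Take $x_0$ in the open base alcove and put $x_m=(w_0\sigma)^m x_0$. By straightness, no wall separates $x_m$ from $x_{m+1}$ for two values of $m$. A wall parallel to $\mathbf v$ that does so for $m$ also does so for $m+e$. Hence all the $x_m$ lie on the same side of each wall parallel to $\mathbf v$.

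The barycentre $x$ of $x_0,\dots,x_{e-1}$ lies on no such wall, and $w_0\sigma(x)=x+\mathbf v$. Move $x$ in the direction $\mathbf v$ so that it avoids all walls. Then $\sigma$-conjugate $w_0$ by the element of $W_{\mathrm{aff}}$ taking $x$ into the base alcove. The result is straight, because a line crosses each wall at most once.
\end{proof}

The segment from $x$ to $x+\mathbf v$ meets open alcoves in points $x_0=x,x_1,\dots,x_r=x+\mathbf v$, one for each alcove. Consecutive alcoves are opposite at the point where the segment passes between them. So $w=w_1\cdots w_r$ with lengths adding, where $w_a$ is the longest element of the Weyl group of a standard parahoric $\cQ_a$. Refine this to a reduced word $w=s_1\cdots s_n$, with $w_1\cdots w_a=s_1\cdots s_{j(a)}$. Let $\cP_j\supset\cB$ be the minimal parahoric of $s_j$. Put $w^{(a)}=w_{a+1}\cdots w_r\sigma(w_1\cdots w_a)$, which is again straight of length $n$.

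\begin{lemma}\label{lem lattices}
For each $0\le a<r$ there are finitely many $\cB$-stable lattices $\Lambda\subset D$, compatible with the slope decomposition, such that $p\Lambda\subset\dot w^{(a)}F_0\Lambda\subset\Lambda$ and their joint stabilizer in $G_1$ is $\cB$.
\end{lemma}
\begin{proof}
Apply \cite[Theorem 2.2.1]{landvogt} to the inclusion of $G$ in the automorphism group of $(D,F_0)$. It gives an injective, equivariant, toral map $y\mapsto\mathrm{val}_y$ from the building of $G_{\Qb}$ to the valuations on $D$. The isoclinic parts $D_\lambda$ are orthogonal for $\mathrm{val}_y$, and $\mathrm{val}_{\sigma y}(F_0u)=\mathrm{val}_y(u)+\lambda$ for $u\in D_\lambda$. For $y$ in our apartment, the weight spaces of the corresponding split torus are orthogonal too.

Let $\nu$ be the Newton cocharacter of $\dot w$, and let $u\in D_\lambda$ have $\nu$-weight $\chi$. Then $\mathrm{val}_{y+\mathbf v}(u)=\mathrm{val}_y(u)-\chi$. Since $w\sigma(x_a)=x_a+\mathbf v$, we get
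\[\mathrm{val}_{x_a}(\dot wF_0u)=\mathrm{val}_{x_a}(u)+\lambda+\chi .\]
The numbers $\lambda+\chi$ are the slopes of $(D,bF_0)$, so they lie in $[0,1]$. Hence all balls for $\mathrm{val}_{x_a}$ are Dieudonn\'e lattices for $\dot wF_0$. Take one period of this lattice chain and translate it by $(\dot w_1\cdots\dot w_a)^{-1}$.
\end{proof}

We say that these lattices have \emph{index} $a$. Let $A_0^\sharp$ be the power of $A_0$ with one factor for each lattice, on which $I$ acts diagonally. From now on $\fM$ is the Rapoport--Zink space of $A_0^\sharp$.

\subsection{Galleries}
\begin{definition}
A \emph{gallery} over a test ring $\OO$ is a tuple $\xi=(g;p_1,\dots,p_n)$, with $g\in G_1(\OO)$ and $p_j\in\cP_j(\OO)$, such that
$\beta_\xi:=g\,p_1\cdots p_n\,\sigma(g)^{-1}\equiv1$.
\end{definition}

Put $g_j=gp_1\cdots p_j$. The element $g_{j(a)}^{-1}\beta_\xi\sigma(g_{j(a)})$ lies in the closure of $\cB\dot w^{(a)}\cB$. The inclusions of Lemma \ref{lem lattices} are closed, $\cB$-bi-invariant conditions. So $g_{j(a)}\Lambda$ is a Dieudonn\'e lattice for $\beta_\xi F_0$ whenever $\Lambda$ has index $a$. Lemma \ref{lem dieudonne}, applied to the sum of these lattices, gives a point $z(\xi)\in\fM(\Spf\OO)$.

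The map $z$ is equivariant for $G^{\scn}(\QQ_p)$ acting by $g\mapsto\gamma g$. It is unchanged by the following operations:
\begin{enumerate}[(O1)]
\item replacing $g$ by an element $g'\equiv g$;
\item replacing $\xi$ by $(g\kappa_0;\ \kappa_{j-1}^{-1}p_j\kappa_j)$, where $\kappa_0,\dots,\kappa_{n-1}\in\cB(\OO)$ and $\kappa_n=\sigma(\kappa_0)$.
\end{enumerate}

\begin{lemma}\label{lem gallery}
Every $I$-deformation of type $b$ has $\beta=\beta_\xi$ for some gallery $\xi$ over $\OO_C$ such that the $p$-divisible group of $z(\xi)$ over $C$ descends to $k$.
\end{lemma}
\begin{proof}
Since $\beta\equiv1$, we have $\beta\in G_1(\OO_C)$. The group $G_1(C)$ is generated by the image of $G^{\scn}(\KK(C))$ and the parahoric subgroup of a maximal torus. By Lang's theorem for the latter, $\beta$ is $\sigma$-conjugate under $G_1(C)$ to an element coming from $G^{\scn}$. Classes in $G^{\scn}$ are determined by their Newton points \cite{kottwitz}. So $g^{-1}\beta\sigma(g)=\dot w$ for some $g\in G_1(C)$.

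By properness, the points $g\dot s_1\cdots\dot s_j$ of $\Fl(C)$ extend to $\OO_C$. Represent them by $g_j\in G_1(\OO_C)$, with $g_n=\beta\sigma(g_0)$, and put $\xi=(g_0;g_{j-1}^{-1}g_j)$. Over $C$, each $g_{j(a)}^{-1}\beta\sigma(g_{j(a)})$ lies in $\cB\dot w^{(a)}\cB$, so it is $\sigma$-conjugate to $\dot w^{(a)}$ under $\cB(C)$.
\end{proof}

The first paragraph also shows that the type of any $I$-deformation comes from $I^{\scn}$.

Let $X\subset\Fl^{n+1}$ be the closed locus of sequences $(c_0,\dots,c_n)$ such that $c_n=\sigma(c_0)$ and each pair $(c_{j-1},c_j)$ has relative position $\le s_j$. A gallery over $\OO_C$ has a \emph{centre} in $X(k)$, given by the reductions of the $g_j$. A \emph{vertex} is a point with $c_0=\dots=c_n$. The group $G^{\scn}(\QQ_p)$ acts transitively on the vertices. Two points are \emph{linked} if they are joined by a chain of irreducible curves in $X$. The proof of the next lemma follows the method of \cite{hz}.

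\begin{lemma}\label{lem linked}
Every point of $X(k)$ is linked to a vertex.
\end{lemma}
\begin{proof}
We prove this for an arbitrary word, by induction on the length of its Demazure product $y$. Let $X_{\le y}\subset\Fl$ be the locus where $(c,\sigma c)$ has relative position $\le y$. The map $c_0:X\to X_{\le y}$ is proper and surjective with connected fibres. So the assertion says that every point of $X_{\le y}$ is linked to a $\sigma$-fixed point, and it only depends on $y$.

The shift $(c_0,\dots,c_n)\mapsto(c_1,\dots,c_n,\sigma c_1)$ identifies the spaces attached to $(s_1,\dots,s_n)$ and $(s_2,\dots,s_n,\sigma s_1)$, and it preserves vertices. Let $s$ be a simple reflection. It follows that the assertions for $y$ and $sy\sigma(s)$ are equivalent if the two elements have the same length. If $sy\sigma(s)$ is shorter, the assertion for $y$ is equivalent to that for $sy$, which holds by induction.

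By \cite{hn} (see \cite[\S\S2--3]{he1}), we may therefore assume that $y=uy'$, where $u$ lies in a finite standard parabolic subgroup normalized by $y'\sigma$, the element $y'$ is straight, and $\cB\dot y\cB$ lies in the $\sigma$-conjugacy class of $\dot y'$. If $y'\ne1$, no pair $(c,\sigma c)$ has relative position $y$. Then $X_{\le y}$ is a union of loci attached to shorter elements, and induction applies. If $y'=1$, then $X_{\le y}$ is a disjoint union of closures of Deligne--Lusztig varieties of full $\sigma$-support. These are irreducible \cite{br} and contain $\sigma$-fixed points.
\end{proof}

\subsection{Leading coefficients}\label{subsec leading}
For each $j$, choose a point $u_j\in\cP_j(W(k)[[T]])$ with $u_j(0)=1$ whose reduction modulo $p$ identifies $\Spf k[[T]]$ with the formal neighbourhood of the origin in the projective line $\cP_j/\cB$. For $\tau\in\sqrt{\fa}$, write $u_j(\tau)\in\cP_j(\OO)$ for its value at $T=[\tau]$. Then $u_j(\tau)\equiv1$. Any element of $\cP_j(\OO)$ that lies in $\cB$ modulo $\sqrt\fa$ is uniquely $u_j(\tau)p'$ with $\tau\in\sqrt\fa$ and $p'\in\cB(\OO)$. The \emph{standard gallery} is
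\[\xi_0=(1;u_1(t_1),\dots,u_n(t_n)),\]
over the completed perfection of $k[[t_1,\dots,t_n]]$.

We also need universal versions of $\xi_0$. Let $J$ be empty, or let $J=\{i\}$ where the $\sigma$-orbit of $s_i$ generates a finite group. Let $\cP$ be $\cB$ in the first case, and the parahoric of that orbit in the second. Let $T_J=\Spec R_J$ be the perfect affine scheme of tuples $(g;p_1,\dots,p_n)$ with
\[g\in\cP,\qquad p_j\in\cP_j\ (j\in J),\qquad p_j\in\cB\ (j\notin J),\qquad g^{-1}\sigma(g)=p_1\cdots p_n .\]
Under (O2), it is a $\cB^n$-torsor over a closed subscheme $X_J\subset X$. The scheme $X_\emptyset$ is the base vertex. Let $\OO_J$ be the completed perfection of $R_J[[t_j:j\notin J]]$. Let $\xi_J$ be the gallery over $\OO_J$ obtained from the universal tuple by replacing $p_j$ with $u_j(t_j)p_j$ for $j\notin J$.

\begin{lemma}\label{lem universal}
Let $\xi=(g;p_j)$ be a gallery over $\OO$ with $g\in\cP(\OO)$. Suppose that for $j\notin J$ we have $p_j=u_j(\tau_j)p'_j$, with $p_j'\in\cB(\OO)$. Then, up to \textup{(O1)}, $\xi$ is the pullback of $\xi_J$ along a continuous map $\OO_J\to\OO$ with $t_j\mapsto\tau_j$.
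\end{lemma}
\begin{proof}
Put $p_j'=p_j$ for $j\in J$, and $e=gp'_1\cdots p'_n\sigma(g)^{-1}\in\cP(\OO)$. Since $e\equiv1$, it is trivial modulo $W(\fa')$ for some ideal of definition $\fa'$. So $h^{-1}=e\,\sigma(e)\sigma^2(e)\cdots$ converges in $\cP(\OO)$, and $h\equiv1$. Then $(hg;p'_j)$ is an $\OO$-point of $T_J$.
\end{proof}

Let $f$ be a section of a line bundle $\cL$ on $\fM$, defined near the image of $X_J$. Identify the pullback of $\cL$ with the base change of its restriction to $T_J$. By Lemma \ref{lem dieudonne}(b) we can expand
\[f(\xi_J)=\sum_m f_m t^m,\qquad m_j\in p^{-c}\ZZ_{\ge0},\]
where $c$ does not depend on $f$ or $\cL$. An exponent is \emph{minimal} if it is minimal in the support for the coordinatewise order. Let $\cN_j$ be the pullback under $c_j:X\to\Fl$ of the line bundle attached to the character by which $\cB$ acts on the tangent line of $\cP_j/\cB$. On a perfect scheme it has powers with exponents in $\ZZ[1/p]$.

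\begin{lemma}\label{lem leading}
\begin{enumerate}[(a)]
\item If $m$ is minimal, then $f_m$ descends to a section of the line bundle $\cL\otimes\bigotimes_{j\notin J}\cN_j^{-m_j}$ on $X_J$.
\item Let $\xi$ be as in Lemma \ref{lem universal} with $J=\emptyset$, over the completed perfection of $k[[t_1,\dots,t_n]]$. If each $\tau_j$ is a unit times $t_j$, then $f(\xi)$ and $f(\xi_\emptyset)$ have the same minimal exponents. This applies in particular to $\xi_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply (O2) to $\xi_J$ with $\kappa\in\cB(k)^n$. By Lemma \ref{lem universal}, the result is, up to (O1), the pullback of $\xi_J$ along an endomorphism $\psi$ of $\OO_J$. Modulo $\sqrt\fa$, the map $\psi$ is the action of $\kappa$ on $T_J$. Moreover $\psi(t_j)=\chi_j t_j+O(t_j^2)$, where $\chi_j$ is the scalar by which $\kappa_{j-1}^{-1}$ acts on the tangent line of $\cP_j/\cB$.

As $z$ is invariant under (O1) and (O2), the map $\psi$ fixes $f(\xi_J)$. The term $\psi(f_{m'}t^{m'})$ is divisible by $t^{m'}$, so only $m'=m$ contributes to the coefficient of $t^m$. Hence $\kappa^*f_m\cdot\prod\chi_j^{m_j}=f_m$. This is the required equivariance, since $k$-points are dense in $\cB^n$.

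(b) As $X_\emptyset$ is a point, (a) shows that the coefficients at minimal exponents of $f(\xi_\emptyset)$ vanish nowhere on $T_\emptyset$. They remain units after the substitution of Lemma \ref{lem universal}.
\end{proof}

\begin{proposition}\label{prop identity}
Let $\gamma\in G^{\scn}(\QQ_p)$, and let $\mathfrak N\subset\fM$ be a closed formal subscheme containing $z(\gamma\xi_0)$. Then $\mathfrak N$ contains $z(\xi)$ for every gallery $\xi$ over $\OO_C$ whose centre is linked to the vertex of $\gamma$.
\end{proposition}
\begin{proof}
We may assume that $\gamma=1$. Let $\xi$ be a gallery over $\OO_C$, and denote reduction to $k$ by a bar. By Lemma \ref{lem lifting}, we have $\bar g_j^{-1}g_j\equiv\kappa_j$ with $\kappa_j\in\cB(\OO_C)$. So (O2) and (O1) bring $\xi$ to the form
\begin{equation}\label{eq normal}
(\bar g;\ \bar p_1\epsilon_1,\dots,\bar p_n\epsilon_n),\qquad \epsilon_j\in\cP_j(\OO_C),\quad\epsilon_j\equiv1,
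\end{equation}
where $(\bar g;\bar p_j)$ may be any gallery over $k$ representing the centre.

Call a point of $X(k)$ \emph{good} if $\mathfrak N$ contains $z(\xi)$ for all $\xi$ centred at it. If a function vanishes on $\xi_0$, it vanishes on $\xi_\emptyset$ by Lemma \ref{lem leading}(b). So the base vertex is good, by \eqref{eq normal} and Lemma \ref{lem universal}.

Every irreducible curve in $X$ is covered by the images of smooth connected affine curves $S$ with two properties. The map $S^{\mathrm{perf}}\to X$ is represented by a gallery $(g;p_j)$ over $\OO(S)^{\mathrm{perf}}$, and its image in $\fM$ lies in an affine open subset. It suffices to show that if one point $s_0$ of such an $S$ is good, then all are.

Given $\epsilon_j$ as in \eqref{eq normal}, consider the gallery $(g;p_j\epsilon_j)$ over $\OO(S)^{\mathrm{perf}}\widehat\otimes_k\OO_C$. An equation of $\mathfrak N$ pulls back to an element $f$ of this ring, which vanishes on the residue disc of $s_0$. Suppose $f\ne0$. After scaling, $f=f_0+f_1$ with $0\neq f_0\in\OO(S)^{\mathrm{perf}}$ and $\|f_1\|<1$. The supremum of $|f_0|$ on the residue disc is $1$, which is a contradiction. So $f=0$, and every point of $S$ is good.
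\end{proof}

\subsection{The number of moduli}
Let $Y$ be the Zariski closure of $\Theta z(\xi_0)$ in the moduli space. It is irreducible.

\begin{proposition}\label{prop lower}
We have $\dim Y\ge n$.
\end{proposition}
\begin{proof}
For $1\le a\le r$, choose a formal point $U_a$ of $\cQ_a$ in $\ell(w_a)$ variables, passing through $1$ and giving coordinates at the origin of the flag variety $\cQ_a/\cB$. Evaluate it at Teichm\"uller representatives. Take $\beta=U_1\cdots U_r$, with the lattices $U_1\cdots U_a\Lambda$ for $\Lambda$ of index $a$. As before, Lemma \ref{lem dieudonne} gives a map $\psi:\Spf k[[t_1^{1/p^c},\dots,t_n^{1/p^c}]]\to\fM$.

The Demazure map onto $\cQ_a/\cB$ is proper and surjective with connected fibres. So $\psi$ sends each $\OO_C$-point to some $z(\xi)$ with centre linked to the base vertex. By Proposition \ref{prop identity}, $\Theta\psi$ factors through $Y$.

Suppose that $\dim Y<n$. Then the closed fibre of $\Theta\psi$ has positive dimension, so $\psi$ is constant on some $\OO_C$-point with $t\ne0$. At this point there is $h\equiv1$ taking $\beta F_0$ to $F_0$ and each $U_1\cdots U_a\Lambda$ to $\Lambda$. By Lemma \ref{lem unique}, $h\in G_1(\OO_C)$. By Lemma \ref{lem lattices}, $hU_1\cdots U_a\in\cB(C)$ for $0\le a<r$. This also holds for $a=r$, since $h\beta=\sigma(h)$. Hence every $U_a$ lies in $\cB(C)$, which means that $t=0$. This is a contradiction.
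\end{proof}

\section{Constructing the varieties}\label{sec construct}

\subsection{An intersection matrix}
Until the end of Section \ref{subsec count}, assume that we are in the \emph{split case}. This means that $G=\Res_{E/\QQ_p}G'$, with $G'$ split over a finite extension $E$ of $\QQ_p$. Let $q=p^e$ be the cardinality of the residue field of $E$.

The group $G_{\Qb}$ is a product of $e$ factors, which $\sigma$ permutes cyclically. Number them $0,\dots,e-1$, and let $\iota_j$ be the factor containing $s_j$. Let $\alpha_j$ be the root of $G'$ underlying the simple affine root of $\sigma^{-\iota_j}s_j$. Order the indices by declaring $j\prec i$ if $\iota_j>\iota_i$, or if $\iota_j=\iota_i$ and $j<i$. Put
\[L_{ij}=p^{\iota_j-\iota_i}\,\varepsilon_{ij}\,\langle\alpha_j,\alpha_i^\vee\rangle,\qquad
\varepsilon_{ij}=\begin{cases}1&j\prec i,\\ (q+1)/2&j=i,\\ q&i\prec j.\end{cases}\]

For $J=\{i\}$, the flag variety $\cP/\cB$ is a product of $e$ projective lines, of types $s_i,\sigma s_i,\dots,\sigma^{e-1}s_i$. The scheme $X_{\{i\}}$ is a perfect projective line with a coordinate $y$ for which
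\[c_j=(y,y^p,\dots,y^{p^{e-1}})\quad (j<i),\qquad c_j=(y^q,y^p,\dots,y^{p^{e-1}})\quad (j\ge i).\]
It contains $q+1=L_{ii}$ vertices, namely the points with $y^q=y$. The tangent line bundle attached to a simple affine root $\alpha$ has degree $\langle\alpha,\alpha'^\vee\rangle$ on the line attached to $\alpha'$. Therefore
\begin{equation}\label{eq degree}
\deg(\cN_j|_{X_{\{i\}}})=L_{ij}\qquad(j\ne i).
\end{equation}

\begin{lemma}\label{lem matrix}
For every nonempty $S\subset\{1,\dots,n\}$ there is a vector $\mathbf e^S\in\RR_{\ge0}^n$ with support $S$ such that $(L\mathbf e^S)_i>0$ for all $i\in S$.
\end{lemma}
\begin{proof}
After multiplying rows and columns by positive numbers, we may replace $L_{ij}$ by $\varepsilon_{ij}(\alpha_i,\alpha_j)$, for a Weyl-invariant inner product. Suppose that $\mathbf e^S$ does not exist. By the theorem of the alternative for linear inequalities, there is a nonzero vector $x\ge0$ supported on $S$ with $\sum_ix_iL_{ij}\le0$ for all $j\in S$. Then
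\[0\ge\sum_{i,j}x_ix_jL_{ij}=\frac{q+1}2\Big|\sum_ix_i\alpha_i\Big|^2,\]
so $\sum x_i\alpha_i=0$. Let $j$ be the first element of the support of $x$ for $\prec$. Then $\sum_ix_iL_{ij}=\frac{q-1}2x_j|\alpha_j|^2>0$, which is a contradiction.
\end{proof}

\subsection{Counting sections}\label{subsec count}
Let $\Gamma$ be the intersection of $I^{\scn}(\QQ)$ with a compact open subgroup of $I^{\scn}(\mathbb A_f^p)$. By finiteness of class numbers, $\Gamma$ has finitely many orbits on the vertices. Hence it has finitely many orbits on the curves $\gamma X_{\{i\}}$, for $\gamma\in G^{\scn}(\QQ_p)$.

\begin{proposition}\label{prop count}
Let $\cL$ be a $\Gamma$-equivariant line bundle on $\fM$. There is a constant $c_0$ such that, for all $d\geq1$, the series $f(\xi_0)$ with $f\in H^0(\fM,\cL^d)^\Gamma$ span a space of dimension at most $c_0d^n$.
\end{proposition}
\begin{proof}
Let $d_0$ bound the degree of $\cL$ on all the curves $\gamma X_{\{i\}}$. Suppose that $f(\xi_0)\neq0$. Let $\Sigma\subset(p^{-c}\ZZ_{\ge0})^n$ be the union of the supports of the series $f(\gamma\xi_\emptyset)$, for $\gamma\in G^{\scn}(\QQ_p)$. We show that $\Sigma$ has a minimal element of size $O(d)$.

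\emph{Step 1: the choice of an exponent.} Put $S_n=\{1,\dots,n\}$ and $\Sigma_n=\Sigma$. Suppose that we have chosen $S_a$ and a nonempty set
\[\Sigma_a\subset\sum_{a'>a}x_{a'}\mathbf e^{S_{a'}}+\RR_{\ge0}^{S_a}.\]
Let $x_a\ge0$ be the largest number such that this inclusion still holds after adding $x_a\mathbf e^{S_a}$ to the sum. Since $\Sigma$ lies in a lattice, there is $j_a\in S_a$ such that some element of $\Sigma_a$ has the same $j_a$-th coordinate as the new sum. Let $\Sigma_{a-1}$ be the set of these elements, and put $S_{a-1}=S_a\setminus\{j_a\}$.

We end with a single exponent $m=\sum_ax_a\mathbf e^{S_a}$. It is the smallest element of $\Sigma$ for the lexicographic order given by $j_n,\dots,j_1$. The last index $i=j_1$ belongs to every $S_a$ with $a\geq1$. Choose $\gamma$ such that $m$ occurs in $f(\gamma\xi_\emptyset)$.

\emph{Step 2: the inequality $(Lm)_i\le d\,d_0$.} Let $\gamma'$ represent a vertex of the curve $\gamma X_{\{i\}}$, and let $t_i$ be a local coordinate on the curve at this vertex. Choose a section of $T_{\{i\}}\to X_{\{i\}}$ over the completed perfection of $k[[t_i]]$. Pulling back $\gamma\xi_{\{i\}}$ gives a gallery $\xi$ in the variables $t_1,\dots,t_n$.

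For the ideal $(t_1,\dots,t_n)$, the first entry of $\gamma'^{-1}\xi$ is $\equiv$ to an element of $\cB$. So after (O1) this gallery is as in Lemma \ref{lem universal} with $J=\emptyset$. We have $\tau_j=t_j$ for $j\ne i$. The parameter $\tau_i$ measures the difference between $c_{i-1}$ and $c_i$, so it is a unit times $t_i^q-t_i$. By Lemma \ref{lem leading}(b), the series $f(\xi)$ and $f(\gamma'\xi_\emptyset)$ have the same minimal exponents.

Taking $\gamma'=\gamma$ shows that $f(\gamma\xi_{\{i\}})\ne0$. Let $m'=(m'_j)_{j\ne i}$ be its lexicographically smallest exponent. By Lemma \ref{lem leading}(a), its coefficient $\phi$ is a nonzero section of $\cL^d\otimes\bigotimes_{j\neq i}\cN_j^{-m'_j}$ on the curve. For each vertex $\gamma'$, the smallest exponent of $f(\gamma'\xi_\emptyset)$ is therefore $(m',\mathrm{ord}_{\gamma'}\phi)$. It is lexicographically at least $m$, with equality for $\gamma'=\gamma$. Hence $m'_j=m_j$ for $j\ne i$, and $\phi$ vanishes to order at least $m_i$ at all $q+1$ vertices. By \eqref{eq degree},
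\[(q+1)m_i\le d\,d_0-\sum_{j\ne i}L_{ij}m_j .\]

\emph{Step 3: conclusion.} Step 2 says that $\sum_ax_a(L\mathbf e^{S_a})_i\le d\,d_0$. Each $(L\mathbf e^{S_a})_i$ is positive by Lemma \ref{lem matrix}. So $\sum_jm_j\le c_1d$, with $c_1$ independent of $f$ and $d$. By Lemma \ref{lem leading}(b), the exponent $m$ occurs in $f(\gamma\xi_0)$. By invariance, we may take $\gamma$ in a fixed finite set of representatives for the $\Gamma$-orbits of vertices.

Thus $f(\xi_0)=0$ as soon as the coefficients of total degree $\le c_1d$ vanish in these finitely many series $f(\gamma\xi_0)$. These are $O(d^n)$ linear conditions on $f$.
\end{proof}

\subsection{Algebraization}\label{subsec existence}
We now drop the assumption that $G$ is split.

\begin{proposition}\label{prop monodromy}
Every $I$-deformation $A$ of type $b$ satisfies $\Mon_\ell(A)\subset I_{\QQ_\ell}$ for all $\ell\ne p$.
\end{proposition}
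\begin{proof}
Suppose first that we are in the split case. Take a gallery $\xi$ as in Lemma \ref{lem gallery}. Its centre is linked to a vertex by Lemma \ref{lem linked}. By weak approximation, $I^{\scn}(\QQ)$ acts transitively on the vertices. Acting by this group only changes the quasi-isogeny to $A_0$ by an element of $I(\QQ)$. So we may assume that the centre is linked to the base vertex.

Let $K_\ell$ be our level at $\ell$, and let $K(\ell^m)\subset K_\ell$ be the principal congruence subgroups. Let $\cA^{(m)}$ be the moduli space with level $K_m=(K_\ell\cap I(\QQ_\ell))K(\ell^m)$ at $\ell$. One group $\Gamma$ leaves all the maps $\Theta_m:\fM\to\cA^{(m)}$ invariant. Let $Y_m$ be the Zariski closure of $\Theta_mz(\xi_0)$.

Choose a projective compactification of $\cA^{(0)}$ with an ample line bundle $\cL$, and compactifications of the $\cA^{(m)}$ that are finite over it. The pullback of $\cL$ to $\fM$ does not depend on $m$. By Proposition \ref{prop count}, the Hilbert polynomial of the closure of $Y_m$ is at most $c_0d^n$ for large $d$, with $c_0$ independent of $m$. By Proposition \ref{prop lower}, it follows that $\dim Y_m=n$ and that the degree of $Y_m$ is at most $n!\,c_0$. So the degrees of the finite maps $Y_m\to Y_0$ are bounded. Hence there is a single finite cover $\widetilde Y\to Y_0$ that maps compatibly onto every $Y_m$.

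By Proposition \ref{prop identity}, $\Theta_mz(\xi)$ lies in $Y_m$ for all $m$. Over $C$, it lifts to one of the finitely many points of $\widetilde Y$ above $\Theta_0z(\xi)$. So all the points $\Theta_mz(\xi)$ are defined over one subfield of $C$ that is finitely generated over $k$. The Galois group of this field acts on the Tate module through $\bigcap_mK_m\subset I(\QQ_\ell)$. This settles the split case.

In general, choose a totally real field $F$ such that $F\otimes\QQ_p$ is a field that splits $I$. The group $I_F=\Res_{F/\QQ}(I\otimes F)$ acts on $A_0\otimes\OO_F$, polarized by means of the trace form, and it is in the split case. The abelian scheme $A\otimes\OO_F$ is an $I_F$-deformation with nontrivial Newton cocharacter. So $\Mon_\ell(A)$ lies in $(I_F)_{\QQ_\ell}\cap\GL(V_\ell(A_0))=I_{\QQ_\ell}$.
\end{proof}

Assume now that $A_0$ is principally polarized. Let $I'\subset I$ be the smallest connected normal $\QQ$-subgroup through which $\nu_b$ factors. Condition (ii) says that $I'=I$. All the $s_j$ belong to $I'$, and we choose the $u_j$ in $I'$.

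Evaluate $\xi_0$ at a continuous embedding $k[[t_1,\dots,t_n]]\subset\OO_C$. Let $\beta_0\in I'(\KK(\OO_C))$ be the resulting element. Over $C$ it lies in $\cB\dot w\cB$, so it has type $b$. The polarized isocrystal $(D,bF_0)$ has a self-dual Dieudonn\'e lattice. Transport it to $\beta_0$ over $C$ and extend it to $\OO_C$ by properness. This gives a principally polarized $I$-deformation $\mathbf A$ whose generic fibre lies in a central leaf of $\cA_g$. Let $Z(A_0,I,b)$ be its closure in that leaf.

\begin{theorem}\label{thm existence}
The variety $Z=Z(A_0,I,b)$ is Tate-linear of dimension $n$, and $\Mon_v(\mathbf A)$ is the scalar extension of $I'$ for every $v$. Moreover, let $A$ be an $I$-deformation of type $b$ whose generic fibre lies in a central leaf, and suppose that $\dim\overline Z(A)=n$. Then the closure of $A$ in its leaf is isogenous to $Z$.
\end{theorem}
\begin{proof}
Let $A^\sharp$ be the abelian scheme over $\OO_C$ given by $\Theta z(\xi_0)$. It is isogenous to a power of $\mathbf A$. Its closure is $Y$, and its $p$-divisible group over $C$ descends to $k$. So $\dim Z=\dim Y\ge n$, by Lemma \ref{lem moduli} and Proposition \ref{prop lower}.

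The group $\Delta=I(\QQ)\cap\cB(\ZZ_p)$ is Zariski dense in $I$. For $\gamma\in\Delta$, the deformation $\gamma A^\sharp$ comes from the gallery $\gamma\xi_0$, which is centred at the base vertex. So it lies in $Y$ by Proposition \ref{prop identity}, and it is dense in $Y$ by Lemma \ref{lem moduli}. By Proposition \ref{prop monodromy} for $I'$, the group $\Mon_\ell(\mathbf A)$ lies in $I'_{\QQ_\ell}$. Lemma \ref{lem rational} now gives a normal $\QQ$-subgroup $I_1\subset I'$ that yields both $\Mon_\ell(\mathbf A)$ and $\Mon_p(\mathbf A)$. It is independent of $\ell$, as it is determined by $\Mon_p(\mathbf A)$.

By Lemma \ref{lem structure}, $\mathbf A$ is an $I_1$-deformation, given by some $\beta_1$. By Lemma \ref{lem unique}, the elements $\beta_1$ and $\beta_0$ are $\sigma$-conjugate in $I$. So $\nu_b$ factors through $I_1$, and $I_1=I'$. The last part of Lemma \ref{lem structure} gives $\delta(Z)=\langle2\rho,\nu_b\rangle=n$. By Proposition \ref{prop criterion}, $Z$ is Tate-linear of dimension $n$.

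Finally, let $A$ be as in the statement. As in the proof of Proposition \ref{prop monodromy}, a power of $A$ is isogenous to some $\Theta z(\xi)$, where the centre of $\xi$ is linked to the base vertex and the generic $p$-divisible group descends to $k$. This point lies in $Y$ by Proposition \ref{prop identity}. By Lemma \ref{lem moduli} its closure has dimension $n$, so it is a generic point of $Y$. The decomposition of $A_0^\sharp$ into factors, and the quasi-isogenies between them, extend over the generic point of $Y$. Comparing first factors shows that the closure of $A$ is isogenous to $Z$.
\end{proof}

The last assertion shows that $Z(A_0,I,b)$ does not depend on our choices, up to isogeny. If $\nu_b$ is trivial, condition (ii) forces $I=1$, and we take $Z(A_0,I,b)$ to be the point $A_0$. This proves Theorem \ref{A}(1).

\section{Interaction with Hecke operators}\label{sec hecke}

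Let $Z$ be a Tate-linear subvariety of positive dimension of a central leaf, and let $\overline Z$ be its closure in $\cA_g$. We will find a point of $\overline Z$ at which the monodromy groups of $Z$ are realized by quasi-isogenies.

\subsection{Hecke symmetries}
Choose a smooth point $x\in Z(k)$ whose Frobenius torus $T\subset\End^0(A_x)^\times$ is a maximal torus of the arithmetic monodromy groups. Such points exist by Serre's theory of Frobenius tori (see \cite[\S4.2]{da1}). Choose a prime $\ell\nmid pN$ that splits $T$. Then $H=\Mon_\ell(A,x)$ is split. Let $H^+\subset H(\QQ_\ell)$ be the subgroup generated by the root groups. It is open of finite index.

Let $\cA_\infty\to\cA_g$ be the tower of symplectic isomorphisms from $T_\ell(A_x)$ to the $\ell$-adic Tate module. The group $\Sp(V_\ell(A_x))$ acts on it by Hecke operators. Let $\widetilde Z$ be the irreducible component of the preimage of $\overline Z$ passing through the tautological lift of $x$. Let $\Pi$ be the image of the geometric fundamental group of the smooth locus of $Z$. It preserves $\widetilde Z$, and $\Pi\cap H^+$ is open in both $\Pi$ and $H^+$. The fibres of $\widetilde Z\to\overline Z$ are finite unions of $\Pi$-orbits, because $\widetilde Z$ is the image of a $\Pi$-torsor over the normalization of $\overline Z$.

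\begin{lemma}\label{lem stable}
The group $H^+$ preserves $\widetilde Z$.
\end{lemma}
\begin{proof}
The torus $T^1=(T\cap\UU(A_x))^\circ$ is anisotropic over $\RR$. So its rational points that are integral away from $\ell$ and trivial modulo $N$ form a cocompact subgroup $\Delta_x$ of $T^1(\QQ_\ell)$. The torus $T$ normalizes $\fb_x$. Hence $\Delta_x$ preserves $Z^{/x}=V(\fb_x)$.

The Hecke operator of $\gamma\in\Delta_x$ fixes the lift of $x$, and it acts on the formal neighbourhood through the action of $\gamma$ on $A_x[p^\infty]$. So $\Delta_x$ preserves $\widetilde Z$. Each root of $H$ is unbounded on $\Delta_x$, and $\Pi$ meets each root group in an open subgroup. Conjugating by $\Delta_x$ shows that each whole root group preserves $\widetilde Z$.
\end{proof}

\begin{proposition}\label{prop finite orbit}
There is a point of $\widetilde Z(k)$ whose $H^+$-orbit has finite image in $\cA_g$.
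\end{proposition}
\begin{proof}
Choose a nonempty closed $H^+$-stable subset $\widetilde S\subset\widetilde Z$ whose image $S\subset\cA_g$ is minimal. Hecke operators at $\ell$ preserve the Ekedahl--Oort strata, so $S$ lies in a single stratum. Suppose that $\dim S>0$.

Pass to the coarse moduli space without level structure, and let $S^*$ be the closure of $S$ in its minimal compactification. The Ekedahl--Oort strata extend to this compactification. A boundary point given by an abelian variety $B$ has the type of $B[p]\times(\mu_p\times\ZZ/p)^{g-\dim B}$. The extended strata are affine \cite[Theorem C]{boxer}, \cite[Corollary I.2.6]{gk}. So the extended stratum of $S$ meets $S^*$ in a dense affine open subset $S^\circ$.

Since $S^*$ is projective, $S^*\setminus S^\circ$ has a component of dimension $\dim S-1$. Its generic point $\eta$ is then a generic point of $S^*\setminus S$. Choose a complete discrete valuation ring $R$, with fraction field $L$, and a map $\Spec R\to S^*$ sending the generic point into $S$ and the closed point to $\eta$. After enlarging $R$, it gives an abelian variety $A$ over $L$ with split semistable bad reduction. Let $B/R$ be the abelian part of its Raynaud extension. Lift $A$ to a point of $\widetilde S(\overline L)$.

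The Galois group of $L$ preserves the corresponding fibre of $\widetilde Z$. So the logarithm of inertia is a nonzero element $\mathsf N\in\Lie H$, with $\mathsf N^2=0$. By the Jacobson--Morozov theorem, there is $h\in H^+$ that preserves the filtration $\operatorname{im}\mathsf N\subset\ker\mathsf N\subset V_\ell$ and acts by $\ell^{-1},1,\ell$ on its graded pieces. The Hecke translates $A_j$ of $A$ defined by the lattices $h^jT_\ell(A)$ lie in $S(\overline L)$. They have the same abelian part $B$, and their monodromy pairings are $\ell^{2j}$ times that of $A$.

Consider the Fourier--Jacobi expansion of a Siegel modular form \cite[Chapter V]{fc}, evaluated at $A_j$. Its constant term is the value of the form at the boundary point $B_L$. The valuations of the other terms tend uniformly to infinity with $j$. So a form vanishing on $S$ vanishes at $B_L$, which shows that $B_L$ is a point of $S^*\setminus S$. It specializes to $\eta$, so it lies over $\eta$. But $A[p]\cong B[p]\times(\mu_p\times\ZZ/p)^{g-\dim B}$ over $\overline L$, so $B_L$ lies in $S^\circ$. This is a contradiction.
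\end{proof}

\subsection{Recovering the datum}
\begin{theorem}\label{thm converse}
There is a datum $(A_0,I,b)$, with $A_0$ a point of $\overline Z$, such that $Z$ is isogenous to $Z(A_0,I,b)$.
\end{theorem}
\begin{proof}
Let $\tilde x_0$ be a point as in Proposition \ref{prop finite orbit}, and let $A_0$ be its abelian variety. The $H^+$-orbit of $\tilde x_0$ is a finite union of orbits of the compact open subgroup $\Pi\cap H^+$, which acts freely. So the stabilizer $\Delta$ of $\tilde x_0$ is a cocompact lattice in $H^+$. By Borel's density theorem, it is Zariski dense in the split group $H$.

Through the level structure, $\Delta$ consists of $\ell$-power quasi-isogenies of $A_0$. Let $I$ be its Zariski closure in $\UU(A_0)$. Then $I_{\QQ_\ell}=H$, so $I$ is connected and semisimple.

Choose an $\OO_C$-point of $\widetilde Z$ that is centred at $\tilde x_0$ and dominates $\overline Z$. Such a point is obtained by embedding into $\OO_C$ a completed local ring of a smooth alteration. Let $A$ be its abelian scheme. Then $\Mon_\ell(A)=I_{\QQ_\ell}$, and $\overline Z(\gamma A)=\overline Z$ for $\gamma\in\Delta$ by Lemma \ref{lem stable}. Lemma \ref{lem rational} gives $\Mon_p(A)=I_{\Qb}$.

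By Lemma \ref{lem structure}, $A$ is an $I$-deformation. Its type $b$ satisfies condition (i), and $\dim Z=\delta(Z)=\langle2\rho,\nu_b\rangle$ by Proposition \ref{prop criterion}. By Theorem \ref{thm existence}, $Z$ is isogenous to $Z(A_0,I,b)$. Comparing the dimensions of the monodromy groups gives $I'=I$, which is condition (ii).
\end{proof}

This completes the proof of Theorem \ref{A}.

\section{Application to Galois representations}\label{sec galois}

Fix a supersingular elliptic curve $E$ over $k$, and put $\mathbb H=\End^0(E)$. Polarized supersingular abelian varieties up to isogeny correspond to positive definite Hermitian spaces over $\mathbb H$. Any two such spaces of the same rank are isometric, so each of them is represented by a principally polarized variety.

\subsection{Exceptional monodromy}
\begin{theorem}\label{thm exceptional}
For every $p$, there are Tate-linear subvarieties of $\cA_7$, $\cA_{26}$ and $\cA_{248}$, of dimensions $3$, $8$ and $23$, with monodromy groups $G_2$, $F_4$ and $E_8$. None of them is isogenous to a component of a central leaf of a Shimura variety of Hodge type.
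\end{theorem}
\begin{proof}
Let $I$ be the $\QQ$-form of $G_2$, $F_4$ or $E_8$ that is compact over $\RR$ and split at all primes \cite{gross}. It has an irreducible representation $V$ over $\QQ$ of dimension $g=7$, $26$ or $248$, with a positive definite invariant form. The Hermitian space $V\otimes\mathbb H$ gives an embedding $I\subset\UU(A_0)$ with $A_0=E^g$. The slopes of $(D,bF_0)$ are the numbers $\frac12+\langle\chi,\nu_b\rangle$, where $\chi$ runs through the weights of $V$.

Let $\alpha$ be a simple root, and consider the maximal Levi subgroup of $I_{\QQ_p}$ obtained by omitting it. Let $b$ be the basic class of this subgroup with Kottwitz invariant $\alpha^\vee$. Then $\nu_b$ is the orthogonal projection of $\alpha^\vee$ onto the line spanned by the fundamental coweight of $\alpha$.

For $G_2$ and $F_4$, take the simple root that is not orthogonal to the highest root $\theta$. Then $\nu_b=\theta^\vee/2$, whose weights on $V$ are $0$ and $\pm\frac12$. Moreover $\langle2\rho,\nu_b\rangle$ is $3$ and $8$ respectively. For $E_8$, take $\alpha_1$ in Bourbaki's numbering. Then $\nu_b=\omega_1^\vee/4$, so that $\langle\theta,\nu_b\rangle=\frac12$ and $\langle2\rho,\nu_b\rangle=92/4=23$. In each case $(A_0,I,b)$ is a datum, and Theorem \ref{thm existence} applies.

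For the last assertion we use an argument of Chai \cite{chai3}. Consider a central leaf of a Shimura variety of Hodge type with group $\mathsf G$, and a large prime $\ell$ that splits $\mathsf G$. The group $\mathsf G(\QQ_\ell)$ permutes the irreducible components of the $\ell$-adic tower over the leaf, and a compact open subgroup has finitely many orbits on them. So the stabilizer of a component is cocompact. It normalizes the monodromy group of that component.

The normalizer of this monodromy group is thus reductive and cocompact, so it contains $\mathsf G^{\mathrm{der}}_{\QQ_\ell}$. Hence the monodromy group is normal in $\mathsf G^{\mathrm{der}}_{\QQ_\ell}$. All simple factors of the latter are of classical type \cite[\S1.3]{deligne}. Since monodromy is invariant under isogeny, the theorem follows.
\end{proof}

\subsection{Abelian varieties with prescribed Tate modules}
\begin{theorem}\label{thm galois}
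Let $A$ be a polarized abelian variety of dimension $g$ over a field $L$ finitely generated over $\FF_p$. Let $r$ be a representation of $\GSp_{2g}$ over $\QQ$ in which each scalar $t$ acts by $t$. Suppose that the weights of $r\circ\nu_A$ lie in $[0,1]$. Then over a finite extension of $L$ there is an abelian variety $J$ with $V_\ell(J)\cong r\circ\rho_\ell$ for all $\ell\ne p$.
\end{theorem}
\begin{proof}
It suffices to treat one prime $\ell$. The others then follow from Chebotarev's theorem and the semisimplicity of Tate modules.

Put $A_0=E^g$ and $I=\UU(A_0)$, an inner form of $\Sp_{2g}$. Every irreducible constituent of $r|_{\Sp_{2g}}$ has the same central character as the standard representation. So it has the same Tits algebra $\mathbb H$ \cite{tits}, and $r$ is realized by an action of $I$ on an $\mathbb H$-vector space. This space has an invariant positive definite Hermitian form, since $I(\RR)$ is compact. We obtain a principally polarized supersingular abelian variety $J_0$ on which $I$ acts by quasi-isogenies, with $V_\ell(J_0)\cong r$. If $A$ is supersingular, we can take $J=J_0$. Assume that it is not.

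Choose $b\in I(\Qb)$ such that $(D(A_0),bF_0)$ has the Newton polygon of $A$. The hypothesis says that $(A_0\times J_0,I,b)$ is a datum. We use the same element $\beta_0$ for this datum and for $(A_0,I,b)$. The deformation of Theorem \ref{thm existence} can then be taken to be a product $\mathbf A\times\mathbf J$. Both $\overline Z(\mathbf A)$ and $\overline Z(\mathbf A\times\mathbf J)$ have dimension $\langle2\rho,\nu_b\rangle$.

This is the dimension of the central leaf $\cC$ containing the generic fibre of $\mathbf A$ \cite{oort}, and $\cC$ is irreducible \cite{co1}. So $\mathbf A$ is generic in $\cC$, and $\mathbf J$ is defined over a finite extension of the function field of $\cC$. The geometric monodromy group of $\mathbf A\times\mathbf J$ is $I$, and a power of the Frobenius of $A_0\times J_0$ is a scalar. Hence there is a normal variety $S$ over a finite field, finite and surjective over a model of $\cC$, such that $V_\ell(\mathbf J)\cong r\circ V_\ell(\mathbf A)$ over the function field of $S$. In particular $V_\ell(\mathbf J)$ is unramified on $S$.

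After a finite extension of $L$, the variety $A$ is isogenous to the fibre of the universal abelian scheme at an $L$-point of $S$. Let $s\in S$ be its image. If $s$ is the generic point we are done. Otherwise, choose a divisorial valuation of the function field of $S$ centred at $s$. By the criterion of N\'eron--Ogg--Shafarevich, $\mathbf J$ has good reduction at this valuation. The reduction is defined over a finitely generated extension of the residue field of $s$, and it has the required Tate module. Spreading it out and specializing to a closed point gives such an abelian variety over a finite extension of that residue field. Its base change to a finite extension of $L$ is $J$.
\end{proof}

Taking $r=\bigwedge^{2i+1}\otimes\,\mathrm{sim}^{-i}$, where $\mathrm{sim}$ is the similitude character, gives the statement about $H^{2i+1}(A)$ made in the introduction. For instance, let $A$ be an abelian threefold with slopes $\frac13$ and $\frac23$. Then over a finite extension there is an abelian variety $J$ of dimension $10$ with $H^3(A)(1)\cong H^1(J)$.

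\end{document}
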